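\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title[Rationality of moduli spaces of Kummer surfaces]{Rationality of moduli spaces of Kummer surfaces of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of Kummer surfaces of $(1,p)$-polarised abelian surfaces, $p$ a prime, is rational if and only if there is no antisymmetric paramodular cusp form of weight $3$ and level $p$. By a theorem of Ibukiyama this happens for exactly $46$ primes, the largest being $241$. The parametrisations come from liftings of explicit theta quotients.
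\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma_t$ be the paramodular group of level $t$, so that $\cA_t=\Gamma_t\backslash\HH_2$ parametrises $(1,t)$-polarised abelian surfaces. Let $\Gamma_t^+$ be its extension by the Fricke involution $V_t$, and $\Gamma_t^*$ its extension by all Atkin--Lehner involutions. Gritsenko and Hulek \cite{GH98} identified $\cK_t=\Gamma_t^*\backslash\HH_2$ with the moduli space of the associated Kummer surfaces. For square-free $t$ they also identified $\cA_t^+=\Gamma_t^+\backslash\HH_2$ with a moduli space of lattice polarised $K3$ surfaces. For a prime $p$ one has $\cK_p=\cA_p^+$.

The canonical differential forms on a smooth model of $\cK_p$ are the antisymmetric paramodular cusp forms of weight $3$. Such forms were constructed as Borcherds products by Gritsenko, Poor and Yuen \cite{GPY} and by Gritsenko and Wang \cite{GW}, beginning with $p=167$. Since they appear so late, Gritsenko and Wang predicted that many of the spaces $\cK_t$ are rational or unirational. Ibukiyama \cite{I22} later computed the geometric genus for all primes. He proved that $S_3(\Gamma_p^+)=0$ if and only if
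\begin{equation}\label{list}
p\le 163\qquad\text{or}\qquad p=179,\ 181,\ 191,\ 193,\ 199,\ 211,\ 229,\ 241.
\end{equation}

The vanishing of the geometric genus of a threefold is much weaker than rationality, and the earlier positive results known to us concern small levels. The rings of modular forms of levels $2$ and $3$ were determined in \cite{IO,D}. Gross and Popescu proved the unirationality of $\cA_t$, and hence of $\cK_t$, for most $t\le 20$ (see \cite{GP}). For primes this approach stops at $11$, because $\cA_p$ has positive geometric genus for $p\ge13$ by \cite{G94}. The space $\cK_{21}$ is uniruled by \cite{GH14}.

In this paper we prove that $\cK_p$ is {\bf rational for all $46$ primes} in \eqref{list} (see Theorem \ref{th:main}). Together with Ibukiyama's theorem, this solves the rationality problem for $\cK_p$ at every prime.

For $p\ge 41$ we construct two Borcherds products of weight $0$ which are holomorphic near a complete rational curve in the boundary of $\cK_p$. Their common level curves are then rational, and a toric boundary divisor is a section of the resulting fibration. The boundary curve passes through the branch divisor of $\cA_p\to\cK_p$, and this is where the Fricke involution enters. The local theory is in \S\ref{sec:lift}, the rationality criterion in \S\ref{sec:crit}, and the products in \S\ref{sec:large}. For $p\le37$ we show in \S\ref{sec:small} that four additive liftings map $\cK_p$ birationally onto a weighted projective space. Some consequences are given in \S\ref{sec:app}.

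Two ideas are borrowed. Our boundary curves correspond to elliptic surfaces with a section of very small height, of the kind studied by Elkies \cite{E}; the first of our five pencils is his family of height $1/30$. The induction on the weight in \S\ref{sec:small} follows the method of Aoki \cite{A} and of Wang and Williams \cite{WW}.

\section{Theta quotients and the main theorem}\label{sec:theta}

Throughout, $t>1$ is square-free. Let $K=\ZZ^3$ with the quadratic form
$$
Q(Y)=\tfrac12(Y,Y)=ab-ts^2,\qquad Y=(b,s,a).
$$
We identify $\left(\begin{smallmatrix}\tau&z\\z&\omega\end{smallmatrix}\right)\in\HH_2$ with $Z=(\tau,z,t\omega)\in K\otimes\CC$. Then $\HH_2$ is the tube domain over the positive cone of $K$, and $\Gamma_t^+$ acts as the stable orthogonal group $\widetilde\Orth^+(U\oplus K)$ (see \cite[Corollary 1.3]{GH98}). This group contains the translations by $K$ and the reflections
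$$
\sigma_Y(Z)=Z+(Y,Z)Y,\qquad Y\in K,\quad Q(Y)=-1.
$$
Its modular forms with trivial character are the \emph{symmetric} paramodular forms. They satisfy $F\circ\sigma_Y=F$. The function field of $\cA_t^+$ consists of the quotients of holomorphic symmetric forms of equal weight.

Put $q=e^{2\pi i\tau}$, $\zeta=e^{2\pi iz}$ and $\xi=e^{2\pi it\omega}$. For $T=(n,r,m)\in\ZZ^3$ we write
$$
e^T=q^n\zeta^r\xi^m,\qquad \langle T,Y\rangle=nb+rs+ma .
$$

The order of a weak Jacobi form $\phi=\sum f(n,r)q^n\zeta^r$ of index $t$ is
$$
\ord(\phi,x)=\min\{n+rx+tx^2: f(n,r)\ne0\}
$$
(see \cite{GSZ}). It is even and $1$-periodic in $x$. It is additive in $\phi$, so it extends to quotients of Jacobi forms. For $x=s/b$ in lowest terms we put
$$
N_x(\phi)=-b^2\ord(\phi,x).
$$

Let $\vartheta$ be the odd Jacobi theta series, $\vartheta_a=\vartheta(\tau,az)$ and $\Delta=\eta^{24}$. We define $\Phi_\ell$ by
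$$
\vartheta_a/\eta^3=\prod_{\ell\mid a}\Phi_\ell .
$$
The function $\Phi_\ell$ is holomorphic, has integral Fourier coefficients, and vanishes exactly where $z$ has order $\ell$ in $\CC/(\ZZ\tau+\ZZ)$. Its weight is $-1$ for $\ell=1$ and $0$ otherwise. For $\ell=1,\dots,10$ the indices are $\frac12,\frac32,4,6,12,12,24,24,36,36$. All orders below are computed from the formula
\begin{equation}\label{ordtheta}
\ord(\vartheta_a/\eta^3,x)=-\tfrac12\{ax\}(1-\{ax\}),
\end{equation}
where $\{\cdot\}$ is the fractional part. We use theta quotients
\begin{equation}\label{psi}
\psi=\Delta\prod_\ell\Phi_\ell^{e_\ell},\qquad e_\ell\ge0,
\end{equation}
of integral index. These are weak Jacobi forms of weight $12-e_1$ with trivial character and no $q^0$-term.

\begin{theorem}\label{th:main}
Let $p$ be a prime. If $p$ belongs to the list \eqref{list}, then $\cK_p$ is a rational variety over $\CC$. Otherwise $\cK_p$ is not uniruled.
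\end{theorem}

The second assertion follows from Ibukiyama's theorem, since a cusp form of weight $3$ extends to a canonical form on a smooth compactification by Freitag's criterion (see \cite[\S6]{GW}). We prove the first assertion.

\section{Liftings of weak Jacobi forms near the boundary}\label{sec:lift}

\subsection{The boundary surface}
The boundary divisor $\xi=0$ is the surface
$$
\cD=(\HH\times\CC)/(\SL_2(\ZZ)\ltimes\ZZ^2)
$$
of elliptic curves with a point. Let $\cD_\ell\subset\cD$ be the curve $\Phi_\ell=0$. The action is free over the complement of $\cD_1\cup\cD_2\cup\cD_3$. Over this complement, the quotient of the $(\tau,z,\xi)$-space by the Jacobi group is a line bundle $\mathcal N$. A punctured neighbourhood of its zero section maps to $\cA_t^+$.

A rational number $x=s/b$ defines the monomial valuation $q^n\zeta^r\mapsto nb+rs$, and hence a toric boundary curve $[x]$ of $\cD$. It depends only on $\pm x$ modulo $1$. A coordinate on it is $v=q^{-s}\zeta^b\in\CC^*$, taken modulo $v\sim v^{-1}$ if $2x\in\ZZ$. Any finite set of rational numbers in $[0,\frac12]$ which contains $0$ and $\frac12$ gives a normal toroidal compactification of $\cD$. Its boundary is the chain of the corresponding curves $[x]$.

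By the product formula for $\vartheta$, the leading term of $\Phi_\ell$ along $[x]$ is a monomial if $b\nmid\ell$. If $b\mid\ell$, it is a monomial times the $(\ell/b)$-th cyclotomic polynomial in $v$.

\subsection{Charts}
Let $c=(0,0,1)\in K$. Let $Y=(b,s,a)\in K$ with $b>0$ and $\gcd(b,s)=1$, and put $x=s/b$. Complete $c,Y$ to a basis of $K$ whose dual monomials are $\Xi,u,v$, with $v$ as above. Then $u$ is a monomial in $q,\zeta$ and is a local equation of $[x]$, while $\Xi$ is $\xi$ times such a monomial. For a Jacobi form $\phi$ of index $t$ we have
\begin{equation}\label{lead}
\phi\,\xi=\Xi\,u^{(Q(Y)-N_x(\phi))/b}\bigl(P(v)+O(u)\bigr),\qquad P\neq0 .
\end{equation}
In particular, there is a unique vector $Y=Y_x(\phi)$ of this shape with $Q(Y)=N_x(\phi)$.

Let $v_0\in\CC^*$ be a point which is not a root of unity. We define the \emph{$Y$-chart} at $v_0$ in two cases.

If $Q(Y)>0$, it is a small polydisc around $(0,0,v_0)$ with coordinates $(\Xi,u,v)$. Its \emph{interior} is the locus $\Xi u\ne0$. We put $c'=Y$.

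If $Q(Y)=-1$, the reflection $\sigma_Y$ fixes $\Xi$ and $v$. It exchanges $u$ with a monomial $u'=\Xi^bv^j/u$, $j\in\ZZ$. The chart is a small polydisc around $(0,0,v_0)$ with coordinates $(\Xi,u+u',v)$, and its interior is the locus $\Xi\ne0$. The divisor $\Xi=0$ is identified with a neighbourhood of $(0,v_0)$ in the $(u,v)$-plane by setting $u'=0$. We put $c'=\sigma_Y(c)=c+bY$.

In both cases $c$ and $c'$ are independent vectors in the closed positive cone. On the interior of the chart, $\operatorname{Im}Z$ is a combination of $c$ and $c'$ with large positive coefficients, up to a bounded vector. Hence the interior maps to $\cA_t^+$.

Consider a convergent series of monomials $e^T$ with $\langle T,c\rangle\ge0$ and $\langle T,c'\rangle\ge0$, and assume that it is $\sigma_Y$-invariant if $Q(Y)=-1$. Such a series is holomorphic on the chart. This is clear if $Q(Y)>0$. If $Q(Y)=-1$, put $m=\langle T,c\rangle$ and $m'=\langle T,c'\rangle$. Up to a power of $v$ we have
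\begin{equation}\label{mono}
e^T=\Xi^{m}u^{(m'-m)/b}=\Xi^{m'}u'^{\,(m-m')/b}.
\end{equation}
So the series is holomorphic on the double cover $uu'=\Xi^bv^j$ of the chart, and it descends. In particular, holomorphic symmetric paramodular forms are holomorphic on all charts.

\subsection{Liftings}
Let $\phi=\sum_{n\ge1}\sum_r f(n,r)q^n\zeta^r$ be a weak Jacobi form of weight $k\ge0$ and index $t$ with no $q^0$-term. Put
\begin{equation}\label{G}
G(\phi)=\sum_{\substack{T=(n,r,m)\\ n,m\ge1}}f(nm,r)\sum_{j\ge1}j^{k-1}e^{jT}=\phi\,\xi+O(\xi^2).
\end{equation}
This series converges near every point $(\tau,z,\xi)$ with $\xi=0$. We use two known theorems.

If $k\ge1$, then $G(\phi)$ continues to a meromorphic symmetric paramodular form of weight $k$. This is the singular additive lifting \cite[Theorem 14.3]{B}; see also \cite{WW}.

If $k=0$ and all $f(n,r)$ are integers, then
$$
B(\phi)=\exp(-G(\phi))=\prod_{n,m\ge1}\prod_r(1-q^n\zeta^r\xi^m)^{f(nm,r)}
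$$
continues to a rational function on $\cA_t^+$. This is the Borcherds product of \cite[Theorem 13.3]{B} in the form of \cite[Theorem 2.1]{GN}; see also \cite[\S3]{GW}. Its weight, Weyl vector and character are trivial because $f(n,r)=0$ for $n\le0$.

\begin{lemma}\label{lem:chart}
Let $Y=(b,s,a)$ be as above, with $Q(Y)>0$ or $Q(Y)=-1$. Assume that $N_x(\phi)\le Q(Y)$ and that
\begin{equation}\label{H}
-b^2\ord(\phi,dx)<d\bigl(b+d\,Q(Y)\bigr)\qquad\text{for } 2\le d\le b/2 .
\end{equation}
Then $G(\phi)/\Xi$ is holomorphic on every sufficiently small $Y$-chart, and its restriction to $\Xi=0$ is $\phi\xi/\Xi$.
\end{lemma}

\begin{proof}
Inequality \eqref{H} holds for $d=1$ by the first assumption, and for $d=b$ because $\ord(\phi,0)\ge1$. If $d\le b/2$, replacing $d$ by $b-d$ preserves the left side and does not decrease the right side. So \eqref{H} holds for $1\le d\le b$.

Let $T=(n,r,m)$ with $m\ge1$ and $f(nm,r)\ne0$. Take $d\equiv m\bmod b$ with $1\le d\le b$, so that $d\le m$. From $nm+rmx+tm^2x^2\ge\ord(\phi,dx)$ we get
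\begin{equation}\label{pair}
mb\,\langle T,Y\rangle\ \ge\ b^2\ord(\phi,dx)+m^2Q(Y).
\end{equation}
If $Q(Y)>0$, the right side exceeds $-mb$. Hence the integer $\langle T,c'\rangle=\langle T,Y\rangle$ is non-negative.

If $Q(Y)=-1$, then $m'=\langle T,c'\rangle=m+b\langle T,Y\rangle$, and \eqref{pair} gives $mm'>d(d-b)$. Since $m'\equiv d\bmod b$, the inequality $m'\le0$ would imply $m'\le d-b$ and $mm'\le d(d-b)$. Hence $m'\ge1$.

We next prove convergence. Put $h=\langle T,c\rangle+\langle T,c'\rangle\ge1$. The discriminant $D=4nmt-r^2$ is a positive multiple of the dual quadratic form at $T$. The plane spanned by $c,c'$ has negative definite orthogonal complement, so $D\le O(h^2)$. As $\phi$ is weak, $D\ge-t^2$, and therefore all coordinates of $T$ are $O(h)$. The standard bound for coefficients of weakly holomorphic forms gives $|f(nm,r)|\le\exp O(1+\sqrt{|D|})\le\exp O(h)$. For any given $M$ we have $|e^T|\le e^{-Mh}$ on a sufficiently small chart. Thus \eqref{G} converges there.

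The sum agrees with the continuation of the lifting (of $-\log B(\phi)$ if $k=0$). Hence it is $\sigma_Y$-invariant if $Q(Y)=-1$. Every term is divisible by $\Xi$, by \eqref{mono} in the second case. The restriction of the quotient to $\Xi=0$, $u\neq0$ is given by the terms with $jm=1$.
\end{proof}

\section{A rationality criterion}\label{sec:crit}

Let $\psi\ne\psi'$ be theta quotients \eqref{psi} of weight $0$ and index $t$, with exponents $e_\ell$ and $e'_\ell$, where $e_2,e_3>0$. Then $w=\psi'/\psi$ is a rational function on $\cD$, and $\ord(w,x)$ is piecewise linear in $x$. Let $\Sigma$ be the set of rational $x\in[0,\frac12]$ for which $w$ restricts to a non-constant function on $[x]$. This set is finite: each $x\in\Sigma$ is a zero of $\ord(w,\cdot)$, and either it is an isolated zero or $\ell x\in\ZZ$ for some $\ell$ with $e_\ell\ne e'_\ell$. For $x\in\Sigma$ we write $N_x=N_x(\psi)=N_x(\psi')$ and $Y_x=Y_x(\psi)$.

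\begin{proposition}\label{prop:crit}
The variety $\cA_t^+$ is rational if the following conditions hold.
\begin{enumerate}
\item[(a)] Whenever $e_\ell+e'_\ell>0$, the function $\ord(w,\cdot)$ is non-negative, non-positive or zero on $\frac1\ell\ZZ$, according as $e'_\ell-e_\ell$ is positive, negative or zero.
\item[(b)] The field $\CC(\cD)$ is purely transcendental over $\CC(w)$.
\item[(c)] For each $x\in\Sigma$ one has $N_x>0$ or $N_x=-1$, and both $\psi$ and $\psi'$ satisfy \eqref{H} for $Y=Y_x$.
\item[(d)] There is $x_0\in\Sigma$ such that $N_{x_0}>0$, the function $w$ has degree one on $[x_0]$, and $Y_{x_0}$ is not $\Orth(K)$-equivalent to $Y_x$ for any other $x\in\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a rational curve in the boundary.}
Compactify $\cD$ by the curves $[x]$ with $x\in\Sigma$ or $\ell x\in\ZZ$, where $\ell$ is as in (a). The closures of these curves $\cD_\ell$ are pairwise disjoint, and $\cD_\ell$ meets $[x]$ only if $\ell x\in\ZZ$. The orders of $w$ along adjacent boundary curves do not have opposite signs, since $\Sigma$ contains the isolated zeros of $\ord(w,\cdot)$. By (a), the zeros and poles of $w$ are therefore disjoint, and $w$ is a morphism to $\PP^1$. It is constant on each of these $\cD_\ell$: if $e_\ell=e'_\ell$, it has no zero or pole on the closure of $\cD_\ell$.

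Let $C$ be a very general fibre of $w$. By (b) it is isomorphic to $\PP^1$. It avoids the closure of $\{\psi=0\}$, and in particular $\cD_1\cup\cD_2\cup\cD_3$. It meets the boundary transversally at finitely many points $v_0\in[x]$, $x\in\Sigma$, none of which is a root of unity.

\emph{Step 2: a neighbourhood of $C$.}
At each of these points take the $Y_x$-chart. Along the complement in $C$ of small discs around them, take a neighbourhood in $\mathcal N$. We glue these pieces along neighbourhoods of annuli in $C$. For $N_x>0$ the gluing map is the identity in the coordinates $(\Xi,u,v)$. For $N_x=-1$ it is $(\Xi,u,v)\mapsto(\Xi,u+u',v)$, which is an isomorphism near the annulus because $u'$ is divisible by $\Xi$ there. After shrinking we obtain a smooth complex threefold $\cU\supset C$.

Remove from $\cU$ the divisor $\cU_0$ given locally by $\xi=0$ or $\Xi=0$, and the divisors $u=0$ in the charts with $N_x>0$. What remains maps to $\cA_t^+$ by a holomorphic map with discrete fibres. Rational functions on $\cA_t^+$ pull back to meromorphic functions on $\cU$.

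\emph{Step 3: the fibration.}
Consider the rational functions
$$
g_1=1-B(\psi),\qquad g_2=\frac{1-B(\psi')}{1-B(\psi)}
$$
on $\cA_t^+$. By \eqref{G}, \eqref{lead} and Lemma \ref{lem:chart}, the function $g_1$ is a local equation of $\cU_0$ at every point of $C$. For the same reason $g_2$ is holomorphic near $C$ and restricts to $w$ on $\cU_0$. Thus $(g_1,g_2)$ is a submersion along its compact fibre $C$. The nearby fibres $C_\gamma$, with $\gamma$ in an open subset of $\CC^2$, are again isomorphic to $\PP^1$. For general $\gamma$, the curve $C_\gamma$ maps to $\cA_t^+$ except at one puncture $u=0$ in each chart with $N_x>0$.

Choose a smooth projective model $X$ of $\cA_t^+$ which dominates the Satake compactification and on which $(1:g_1:g_2)$ is a morphism. Let $X\to W$ be its Stein factorisation. A general $C_\gamma$ maps onto a general fibre of $X\to W$. Hence these fibres are rational curves.

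\emph{Step 4: a section.}
By (d) exactly one chart belongs to $x_0$. On its divisor $u=0$ the functions $g_1,g_2$ are local coordinates. So this divisor maps into a prime divisor $E\subset X$ which dominates $W$ and lies over the Satake boundary.

The monodromy around a puncture of $C_\gamma$ belonging to $x$ is the translation by $Y_x$. Its conjugacy class in $\Orth(U\oplus K)$ determines the $\Orth(K)$-orbit of $Y_x$. Indeed, since $Q(Y_x)\ne0$, the square of its logarithm has the isotropic line of the cusp as its image. The monodromy around a general point of $E$ is a fixed conjugacy class $\delta$. If the puncture belonging to $x$ maps to $E$, then the translation by $Y_x$ is conjugate to a positive power of $\delta$. The same holds for $x_0$. As $Y_x$ and $Y_{x_0}$ are primitive, they are then equivalent, and $x=x_0$ by (d). So $E$ meets a general fibre in a single point, and $X$ is birational to $E\times\PP^1$.

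Finally, $Y_{x_0}$ lies in the open positive cone. Therefore the leading coefficient in $u$ of a holomorphic paramodular form is a Laurent polynomial in $\Xi,v$. This embeds $\CC(E)$ in $\CC(\Xi,v)$. By Castelnuovo's theorem $E$ is rational, and so is $X$.
\end{proof}

\section{The levels $p\ge41$}\label{sec:large}

\subsection{Five pencils}
Write $[a,b]=\vartheta_{a+b}\vartheta_{a-b}$. We apply the Weierstrass relation $[a,b][c,d]=[a,c][b,d]-[a,d][b,c]$ to the quadruples $(3,2,1,0)$, $(4,2,1,0)$, $(4,3,1,0)$, $(5,3,2,1)$, $\frac12(11,7,5,3)$ and $\frac12(13,7,3,1)$. This gives
\begin{align*}
\Phi_5&=\Phi_2^4\Phi_4-\Phi_3^3,&
\Phi_6&=\Phi_5-\Phi_4^2,&
\Phi_7&=\Phi_3^3\Phi_5-\Phi_2^4\Phi_4^3,\\
\Phi_8&=\Phi_7-\Phi_5\Phi_6,&
\Phi_9&=\Phi_5\Phi_8-\Phi_6\Phi_7,&
\Phi_{10}&=\Phi_4^2\Phi_8-\Phi_6\Phi_7 .
\end{align*}
By the Tate normal form, $\CC(\cD)$ is generated by $\lambda=\Phi_3^3/(\Phi_2^4\Phi_4)$ and $\Phi_4/\Phi_2^4$ (this also follows from Lemma \ref{lem:ring} below). Put
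$$
\alpha=\frac{\Phi_4^2\Phi_8}{\Phi_6\Phi_7},\qquad
\beta=\frac{\Phi_5\Phi_8}{\Phi_6\Phi_7},\qquad \kappa=\frac\alpha\beta .
$$
The first four identities give
$$
\frac{\Phi_4}{\Phi_2^4}=\kappa(1-\lambda),\qquad
\beta-\alpha=\frac{\Phi_8}{\Phi_7}=1-\frac{(1-\lambda)(1-\kappa)}{\lambda-\kappa}.
$$
Hence $\CC(\cD)=\CC(\alpha,\beta)$. We use the functions
\begin{gather*}
w_1=\frac{\Phi_5}{\Phi_4^2}=\frac\beta\alpha,\qquad
w_2=\frac{\Phi_6\Phi_7}{\Phi_{10}}=\frac1{\alpha-1},\qquad
w_3=\frac{\Phi_7\Phi_{10}}{\Phi_8\Phi_9}=\frac{\alpha-1}{(\beta-1)(\beta-\alpha)},\\
w_4=\frac{\Phi_5\Phi_6\Phi_7\Phi_{10}}{\Phi_4^4\Phi_8\Phi_9}=\frac{\beta(\alpha-1)}{\alpha^2(\beta-1)},\qquad
w_5=\frac{\Phi_7\Phi_{10}^2}{\Phi_4^2\Phi_8^2\Phi_9}=\frac{(\alpha-1)^2}{\alpha(\beta-1)(\beta-\alpha)} .
\end{gather*}
They all satisfy (b). Indeed, each of the first four is fractional linear in $\alpha$ or in $\beta$, and $1/w_5=\alpha\rho(\rho-1)$ with $\rho=(\beta-1)/(\alpha-1)$.

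Table \ref{tab:ord} is computed from \eqref{ordtheta}. In it $\psi_0=\Delta\Phi_1^{12}\Phi_2^6$, a form of weight $0$ and index $15$. The functions $\ord(w_i,\cdot)$ are linear between consecutive rows. The only change of sign between consecutive rows occurs for $w_5$, at $x=\frac4{15}$. The last five columns show that the sign condition in (a) holds for $\ell\le6$ in the case of $w_1$, for $\ell\le8$ and $\ell=10$ in the case of $w_2$, and for $\ell\le10$ in the other cases.

\begin{table}[ht]
\caption{The numbers $N_x(\cdot)$}\label{tab:ord}
\small
\[
\setlength{\arraycolsep}{3.2pt}
\begin{array}{|c|r|rrrrrrrr|rrrrr|}
\hline
x&\psi_0&\Phi_3&\Phi_4&\Phi_5&\Phi_6&\Phi_7&\Phi_8&\Phi_9&\Phi_{10}&w_1&w_2&w_3&w_4&w_5\\ \hline
0&-1&0&0&0&0&0&0&0&0&0&0&0&0&0\\
1/10&-25&6&4&8&-2&6&-4&-6&-16&0&20&0&-10&-20\\
1/9&-15&5&3&6&-3&3&-6&-9&-9&0&9&9&0&0\\
1/8&-7&4&2&4&-4&0&-8&-4&-4&0&0&8&0&8\\
1/7&-1&3&1&2&-5&-3&-3&-1&-1&0&-7&0&-7&0\\
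1/6&3&2&0&0&-6&0&0&0&0&0&-6&0&-6&0\\
1/5&5&1&-1&-2&-2&1&1&-1&-1&0&0&0&0&0\\
2/9&21&2&-6&-3&-3&3&3&-9&0&9&0&9&27&18\\
1/4&5&0&-2&0&0&0&0&0&0&4&0&0&8&4\\
2/7&17&-2&-3&1&1&-5&2&3&-4&7&0&-14&0&-14\\
3/10&35&-6&-4&2&2&-6&4&6&-14&10&10&-30&-10&-40\\
1/3&3&-1&0&0&0&0&0&0&0&0&0&0&0&0\\
3/8&17&-4&2&-4&4&0&-8&4&4&-8&0&8&0&16\\
2/5&5&-1&1&-3&2&-1&-1&1&1&-5&0&0&-5&0\\
3/7&5&-1&2&-3&4&-6&1&-2&5&-7&-7&0&-7&0\\
4/9&3&-1&3&-3&6&-6&3&-9&9&-9&-9&9&0&9\\
1/2&-1&0&0&0&0&0&0&0&0&0&0&0&0&0\\ \hline
\end{array}
\]
\end{table}

Suppose that $\ord(w,x)=0$. The zeros and poles of $w$ on $[x]$ come from the cyclotomic factors and from the two ends of $[x]$. At the end facing a Farey neighbour $s'/b'$ the order is $b'\ord(w,s'/b')$. Counting zeros, we find the sets $\Sigma$ and the cycles $\sum_{x\in\Sigma}\deg(w|_{[x]})\,[x]$:
\begin{equation}\label{cycles}
\begin{aligned}
w_1:\ &2[0]+[\tfrac12]+[\tfrac13]+[\tfrac15],\\
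w_2:\ &4[0]+2[\tfrac12]+[\tfrac13]+[\tfrac15]+[\tfrac25]+[\tfrac27]+[\tfrac18],\\
w_3:\ &5[0]+2[\tfrac12]+3[\tfrac13]+2[\tfrac14]+[\tfrac15]+[\tfrac25]+[\tfrac17]+[\tfrac37]+[\tfrac1{10}],\\
w_4:\ &9[0]+3[\tfrac12]+2[\tfrac13]+3[\tfrac15]+2[\tfrac27]+[\tfrac18]+[\tfrac38]+[\tfrac19]+[\tfrac49],\\
w_5:\ &9[0]+4[\tfrac12]+4[\tfrac13]+2[\tfrac15]+2[\tfrac25]+[\tfrac17]+[\tfrac37]+2[\tfrac19]+[\tfrac4{15}].
\end{aligned}
\end{equation}

\subsection{Proof of Theorem \ref{th:main} for $p\ge41$}
For each of the $34$ primes $p\ge41$ in \eqref{list}, Table \ref{tab:large} gives a pencil $w$ and a form
$$
\psi=\psi_0\,\Phi_3^{e_3}\cdots\Phi_{10}^{e_{10}}
$$
of index
$$
15+4e_3+6e_4+12(e_5+e_6)+24(e_7+e_8)+36(e_9+e_{10})=p .
$$
The exponents are written as a string of digits. In each row $\psi'=w\psi$ also has non-negative exponents.

We always have $N_0=N_{1/2}=-1$. The third column lists $N_x$ at the other points of $\Sigma$. The fourth column lists $\max(N_x(\psi),N_x(\psi'))$ at the remaining multiples of points of $\Sigma$. These entries are read off from Table \ref{tab:ord}, or from \eqref{ordtheta} for the denominator $15$.

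\begin{table}[p]
\caption{Theta quotients of weight $0$ and prime index $p\ge41$}\label{tab:large}
\small
\[
\renewcommand\arraystretch{1.15}
\begin{array}{|c|c|l|l|}
\hline
w_1&e_3\ldots e_{10}&\frac13,\frac15&\frac25\\ \hline
41&23000000&1,\mathbf4&6\\
43&42000000&-1,\mathbf7&3\\
47&22100000&1,\mathbf3&2\\
53&23100000&1,\mathbf2&3\\
59&22200000&1,\mathbf1&-1\\
61&43100000&-1,\mathbf4&1\\
67&42200000&-1,\mathbf3&-3\\
71&22300000&\mathbf1,-1&-4\\
73&43200000&-1,\mathbf2&-2\\
79&42300000&-1,\mathbf1&-6\\ \hline\hline
w_2&&\frac13,\frac15,\frac25,\frac27,\frac18&\frac14,\frac17,\frac37,\frac38\\ \hline
83&22100001&1,2,3,4,\mathbf5&1,8,9,13\\
89&23100001&1,1,4,1,\mathbf7&-1,9,11,15\\
97&41110001&-1,3,2,4,\mathbf7&3,8,9,7\\
101&23200001&1,-1,1,2,\mathbf{11}&-1,11,8,11\\
103&42110001&-1,2,3,1,\mathbf9&1,9,11,9\\
107&22101001&1,3,2,-1,\mathbf5&1,5,3,13\\
109&41210001&-1,1,-1,5,\mathbf{11}&3,10,6,3\\
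113&23100101&1,\mathbf2,3,3,-1&-1,6,12,7\\
127&42110101&-1,3,\mathbf2,3,1&1,6,12,1\\
131&22211001&1,-1,1,1,\mathbf5&1,2,4,13\\
139&42210101&-1,1,-1,4,\mathbf5&1,8,9,-3\\
149&23201101&1,1,-1,-1,\mathbf3&-1,5,3,3\\
151&42220101&-1,-1,1,\mathbf5,1&1,3,13,1\\ \hline\hline
w_3&&\frac13,\frac14,\frac15,\frac25,\frac17,\frac37,\frac1{10}&\frac27,\frac3{10}\\ \hline
137&23101110&1,-1,3,\mathbf2,3,-1,3&5,17\\
157&43111110&-1,-1,3,2,4,1,\mathbf{13}&2,7\\
181&43221110&-1,-1,-1,1,1,2,\mathbf{19}&4,11\\
193&43111120&-1,-1,2,3,3,-1,\mathbf7&5,13\\
199&42211111&-1,1,1,-1,\mathbf4,1,1&2,-1\\
211&42221111&-1,1,-1,1,-1,\mathbf5,-1&3,1\\
229&43211211&-1,-1,1,-1,\mathbf2,4,1&1,-1\\
241&43211121&-1,-1,-1,1,\mathbf4,1,-1&2,1\\ \hline\hline
w_4&&\frac13,\frac15,\frac27,\frac18,\frac38,\frac19,\frac49&\frac14,\frac25,\frac17,\frac37,\frac29\\ \hline
163&44111110&-1,2,-1,5,5,\mathbf8,2&5,3,5,3,23\\
191&26201210&1,-1,-1,1,1,\mathbf7,4&1,1,5,3,10\\ \hline\hline
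w_5&&\frac13,\frac15,\frac25,\frac17,\frac37,\frac19,\frac4{15}&\frac27,\frac29,\frac49,\frac1{15},\frac2{15},\frac7{15}\\ \hline
179&24201210&1,1,-1,\mathbf3,-1,1,1&5,13,7,31,19,19\\ \hline
\end{array}
\]
\end{table}

We check the hypotheses of Proposition \ref{prop:crit}. Conditions (a) and (b) were verified above. If $b'$ is the denominator of $dx$, then \eqref{H} for both forms reads
$$
(b/b')^2\max\bigl(N_{dx}(\psi),N_{dx}(\psi')\bigr)<d(b+dN_x),\qquad 2\le d\le b/2 .
$$
This holds in every row, which gives (c). For example, let $p=241$. For $x=\frac1{10}$ and $d=2,3,4,5$ the inequalities are $-4<16$, $1<21$, $4<24$ and $-25<25$. For $x=\frac17$ they are $2<30$ and $1<57$, and for $x=\frac37$ they are $4<18$ and $2<30$. For $x=\frac14,\frac15,\frac25$ they are $-4<4$, $1<6$ and $-1<14$.

For (d) we take as $x_0$ the point whose entry is in bold. It has coefficient one in \eqref{cycles}. Unless $p=59$, the number $N_{x_0}=Q(Y_{x_0})$ differs from all other $N_x$, $x\in\Sigma$, so (d) holds.

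For $p=59$ we must distinguish $Y_{1/5}=(5,1,12)$ from $Y_{1/3}=(3,1,20)$. The orthogonal complement of the first vector contains $(4,1,14)$, where $Q=-3$. The complement of the second has the basis $(2,1,26)$, $(9,3,58)$. In this basis $-Q$ is the reduced form $7X^2+4XX'+9X'^2$, which does not represent $3$. So the two vectors are inequivalent. \qed

\section{The levels $p\le37$}\label{sec:small}

For $1\le n\le4$ put $\Sigma_n=\{0\}\cup\{1/b:2\le b\le n\}$. Consider quotients of Jacobi forms which have index $0$, are holomorphic outside $\cD_1\cup\dots\cup\cD_n$, and have non-negative order at each $x\in\Sigma_n$. They span a ring $R_n$, graded by the weight.

Moving the marked point to $(0,0)$ and making its tangent horizontal brings the Weierstrass equation to the form $y^2+a_1xy+a_3y=x^3+a_2x^2$, with
$$
a_1=\wp''/\wp',\qquad a_2=3\wp-a_1^2/4=\wp(z)-\wp(2z),\qquad a_3=\wp' .
$$
We define forms of weight one by $y_2=a_3/a_2$, $y_4=y_2-a_1$ and $y_3=a_2/y_4$. Since $\wp'(2z)=a_1a_2-a_3$, the classical theta formulas give, up to constant factors,
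\begin{equation}\label{y}
y_2=\frac{\Phi_2^3}{\Phi_1\Phi_3},\qquad
y_3=\frac{\Phi_3^2}{\Phi_1\Phi_2\Phi_4},\qquad
y_4=\frac{\Phi_4}{\Phi_1\Phi_2\Phi_3}.
\end{equation}
By \eqref{ordtheta}, $y_b$ has order $1/b$ at $1/b$ and order $0$ at the other points of $\Sigma_4$.

\begin{lemma}\label{lem:ring}
The rings $R_n$ are the polynomial rings
$$
R_1=\CC[\wp,\wp',g_2],\quad R_2=\CC[a_1,a_2,a_3],\quad R_3=\CC[y_2,y_4,a_2],\quad R_4=\CC[y_2,y_3,y_4].
$$
\end{lemma}

\begin{proof}
Denote the rings on the right by $P_n$. We have $P_1\subset P_2\subset P_3\subset P_4$, since $g_2=12\wp^2-2a_1a_3$. By \eqref{y} we also have $P_n\subset R_n$. The spectrum of $P_1[1/\Delta]$ is the space of elliptic curves with a non-zero differential and a non-zero point. In $P_2$ the discriminant $\Delta$ is divisible by $a_3=y_2y_3y_4$. Hence passing to $P_n[1/\Delta]$ for $n=2,3,4$ successively inverts $a_3$, $a_2$ and $y_4$, which removes the points of order $2$, $3$ and $4$. Thus $R_n\subset P_n[1/\Delta]$.

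Singular Weierstrass cubics with a marked affine point form an irreducible variety. So $\Delta$ has exactly $n$ prime factors in $P_n$: one from this variety and, for $n\ge2$, the $n-1$ factors of $a_3$.

Each valuation $\ord(\cdot,x)$, $x\in\Sigma_n$, defines a homogeneous prime ideal of $P_n$ containing $\Delta$. These $n$ ideals are distinct, by the orders of the $y_b$. They have height one, because the functions $\wp^2/g_2$, $a_1^2/a_2$, $y_4/y_2$ and $y_3/y_2$ are non-constant on $[0]$, $[\frac12]$, $[\frac13]$ and $[\frac14]$ respectively, and their denominators have order $0$ there. Hence these ideals are generated by the prime factors of $\Delta$. An element of $P_n[1/\Delta]$ with non-negative orders on $\Sigma_n$ therefore lies in $P_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} for $p\le37$]
Take $n$ and $\Theta=\Delta\Phi_1^{e_1}\cdots\Phi_n^{e_n}$ from Table \ref{tab:small}. The form $\Theta$ has index $p$ and positive weight $12-e_1$. By \eqref{ordtheta}, $N_x(\Theta)=\pm1$ for $x\in\Sigma_n$, and the value is $-1$ when $2x\in\ZZ$. Put $Y_x=Y_x(\Theta)$.

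\begin{table}[ht]
\caption{The exponents $(e_1,\dots,e_n)$ for $p\le37$}\label{tab:small}
\small
\[
\renewcommand\arraystretch{1.2}
\begin{array}{|c|llll|}
\hline
n=1&2:(4)&3:(6)&5:(10)&\\
n=2&7:(8,2)&11:(10,4)&13:(11,5)&\\
n=3&17:(11,5,1)&19:(10,4,2)&&\\
n=4&23:(11,5,1,1)&29:(11,5,1,2)&31:(11,5,3,1)&37:(11,5,3,2)\\ \hline
\end{array}
\]
\end{table}

Let $h_1,h_2,h_3$ be the generators of $R_n$. Their poles along $\Phi_1,\Phi_2,\Phi_3,\Phi_4$ have order at most $3,2,1,1$. So the $\Theta h_i$ are weak Jacobi forms with no $q^0$-term. The four forms $\Theta$ and $\Theta h_i$ satisfy the hypotheses of Lemma \ref{lem:chart} for each $Y_x$, $x\in\Sigma_n$. Indeed, the only instance of \eqref{H} has $b=4$ and $d=2$, and there the left side is negative and the right side positive. We obtain meromorphic symmetric paramodular forms
$$
H_0=G(\Theta),\qquad H_i=G(\Theta h_i)/G(\Theta),\quad i=1,2,3 .
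$$

Call a meromorphic symmetric form \emph{regular} if it is holomorphic near all points $(\tau,z,\xi)$ with $\xi=0$ and $\Phi_1\cdots\Phi_n\ne0$, and on all sufficiently small $Y_x$-charts, $x\in\Sigma_n$. The restriction of a regular form to $\xi=0$ lies in $R_n$. Holomorphic symmetric forms are regular.

By \eqref{lead} and Lemma \ref{lem:chart}, $H_0$ is a local equation of the divisor $\xi=0$, or $\Xi=0$, at all the points in question. It follows that $H_1,H_2,H_3$ are regular and restrict to $h_1,h_2,h_3$. It also follows that a regular form with zero restriction is $H_0$ times a regular form.

By Lemma \ref{lem:ring}, every regular form can therefore be written as
$$
F=P(H_1,H_2,H_3)+H_0F',
$$
where $P$ is a polynomial and $F'$ is regular of smaller weight. A regular form of negative weight is divisible by every power of $H_0$, so it vanishes. By induction, every holomorphic symmetric form is a polynomial in $H_0,\dots,H_3$. Thus $\CC(\cK_p)$ is the field of fractions of weight zero in these four forms. It has transcendence degree $3$, so the forms are algebraically independent. Hence $\cK_p$ is birational to a weighted projective space, which is rational.
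\end{proof}

\section{Applications}\label{sec:app}

\subsection{Moduli of $K3$ surfaces and abelian surfaces}
By \cite[Proposition 1.4]{GH98}, $\cA_p^+$ is the moduli space of $K3$ surfaces polarised by $\langle2p\rangle\oplus2E_8(-1)$. Moreover $\cA_p\to\cA_p^+$ has degree two, and $\cA_p$ is not unirational for $p\ge13$ by \cite{G94}. Theorem \ref{th:main} therefore gives the following.

\begin{corollary}
The moduli space of $\langle2p\rangle\oplus2E_8(-1)$-polarised $K3$ surfaces is rational exactly for the primes in \eqref{list}. For the primes $p\ge13$ in \eqref{list}, the degree of irrationality of $\cA_p$ is $2$.
\end{corollary}

\subsection{Class numbers and type numbers}
The modular curve $X_0^+(p)$ is rational exactly when the class number and the type number of the definite quaternion algebra of discriminant $p$ coincide. This is the classical description of Ogg's fifteen primes, and it now has an analogue in genus two. Let $H$ and $T$ be the class number and the type number of the non-principal genus of binary quaternion hermitian lattices of discriminant $p$. By \cite[\S2]{I22} one has $\dim S_3(\Gamma_p^+)=H-T$.

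\begin{corollary}
For a prime $p$ the following are equivalent:
\begin{enumerate}
\item $\cK_p$ is rational;
\item $\cK_p$ is uniruled;
\item there is no non-zero antisymmetric paramodular cusp form of weight $3$ and level $p$;
\item $H=T$.
\end{enumerate}
\end{corollary}

Proposition \ref{prop:crit} also applies to composite square-free levels. We do not know whether the first three conditions remain equivalent for all $\cK_t$.

\end{document}
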